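\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\BM}{\mathcal{B}}
\newcommand{\e}{\varepsilon}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}
\title[Wolff's inequality for multiplicative chaos]
{Wolff's inequality for multiplicative chaos and Kahane's degeneracy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give necessary and sufficient conditions on an arbitrary finite measure $\sigma$ for the multiplicative chaos built on $\sigma$ to be nondegenerate, and for it to have a finite moment of order $r>1$. This solves Kahane's degeneracy problem for log-correlated Gaussian fields and for all cascades with independent weights.

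In the Gaussian case the $r$-th moment is comparable to a Wolff energy of $\sigma$, and the nondegenerate part of $\sigma$ is singled out by an explicit integral test.

The moment estimates rest on Verbitsky's description of norms in discrete Littlewood--Paley spaces by local averages with a small exponent, which we apply to a random potential along one branch of the cascade.
\end{abstract}
\maketitle

\section{Introduction}\label{sect:intro}

Let $T=[0,1)^d$, and write $\mathcal M^+(T)$ for the set of finite Borel measures on $T$. For $1<r<\infty$, $\beta>0$ and $0\le\e\le1$, the truncated Wolff energy of $\sigma\in\mathcal M^+(T)$ is
\[
\mathcal E^\e_{\beta,r}[\sigma]=\int_T\int_\e^2
\Big[\frac{\sigma(B(x,\rho))}{\rho^{\beta}}\Big]^{r-1}\frac{d\rho}{\rho}\,d\sigma(x).
\]
If $\beta<d$, then Wolff's inequality (\cite{HW}, \cite[Sec.~4.5]{AH}) states that
\begin{equation}\label{wolff}
\mathcal E^0_{\beta,r}[\sigma]\approx\int_{\R^d}(G_\alpha*\sigma)^r\,dx,
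\qquad \alpha=\frac{d-\beta}{r'},
\end{equation}
where $G_\alpha$ is the Bessel kernel and $r'=\frac r{r-1}$. We will show that the same energy controls a random operator, with expectation in place of the integral over $\R^d$.

Let $X_\e$, $0<\e\le1$, be continuous centered Gaussian fields on $\overline T$ whose covariances $\Gamma_\e$ satisfy
\begin{equation}\label{cov}
\Big|\Gamma_\e(x,y)-\log\frac1{\max(|x-y|,\e)}\Big|\le C_0 .
\end{equation}
The standard examples are mollifications of a log-correlated field, such as the planar Gaussian free field. For $\gamma>0$, Gaussian multiplicative chaos on $\sigma$ is the limit of the random measures
\[
M_\e(dx)=\exp\Big(\gamma X_\e(x)-\frac{\gamma^2}{2}\Gamma_\e(x,x)\Big)\,\sigma(dx)
\]
(see \cite{K1}, \cite{RV}, \cite{Sh}). Its discrete model is Mandelbrot's cascade, in which the exponential is replaced by a product of independent weights of mean one attached to nested cubes.

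For Lebesgue measure, the basic questions were answered by Kahane and Peyri\`ere \cite{KP} for cascades with identically distributed weights, and by Kahane \cite{K1} in the Gaussian case. The masses $M_\e(T)$ are uniformly integrable if and only if $\gamma^2<2d$, and bounded in $L^r$ if and only if $r<2d/\gamma^2$. Kahane \cite{K2} showed that an arbitrary $\sigma$ is the sum of a \textit{regular} part, whose mass is preserved in mean, and a \textit{singular} part, on which the chaos vanishes. His degeneracy problem is to identify these two parts.

For cascades whose weights take one nonzero value, that is, for percolation on trees, the answer is given by linear potential theory (\cite{F1}, \cite{Ly}). For other weights and for Gaussian fields, the available conditions are stated in terms of energies or dimensions of $\sigma$ (\cite{K1}, \cite{F2}, \cite{Be}). The sharpest we know for cascades are due to Barral and Jin \cite{BJ}. They compare the Hausdorff dimensions of $\sigma$ with the entropy of the weights, and for general $\sigma$ they leave the case of equality undecided. The size-biasing method (\cite{LPP}, \cite{WW}, \cite{BK}) shows that convergence of a certain random series is sufficient, and that boundedness of its terms is necessary.

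The situation for moments is similar. The growth rate of $\sum_Q\sigma(Q)^r$ over cubes of a given size decides the matter except at the threshold (see \cite{F2}). Critical moments of the classical cascade are studied in \cite{HQW}. To our knowledge, neither question has had an exact answer for general $\sigma$.

In this paper we answer both. We begin with the Gaussian case.

\begin{Thm}\label{thm:moments}
Let $\gamma>0$, $1<r<\infty$, $\beta=\gamma^2r/2$, and let $\sigma\in\mathcal M^+(T)$ be nonzero. The following conditions are equivalent.

(i) $\sup_\e\E\, M_\e(T)^r<\infty$.

(ii) $\mathcal E^0_{\beta,r}[\sigma]<\infty$.

(iii) $r<2d/\gamma^2$, and $G_\alpha*\sigma\in L^r(\R^d)$ for $\alpha=(r-1)\big(\frac dr-\frac{\gamma^2}2\big)$.

Moreover, for every $0<\e\le1$,
\begin{equation}\label{main}
\E\, M_\e(T)^r\approx\mathcal E^\e_{\beta,r}[\sigma],
\end{equation}
with constants that depend only on $\gamma$, $r$, $d$ and $C_0$.
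\end{Thm}

\begin{Rem}
Let $1<r<2d/\gamma^2$. By the dual definition of capacity \cite[Theorem 2.2.7]{AH}, a compact set $F\subset T$ carries a nonzero measure whose chaos is bounded in $L^r$ if and only if its Bessel capacity $C_{\alpha,r'}(F)$ is positive.
\end{Rem}

To describe the regular part of $\sigma$, we put, for $x\in T$ and $t\ge1$,
\begin{align*}
f_x(t)&=\frac1\gamma\log\frac1{\sigma(B(x,e^{-t}))}-\frac{\gamma t}2,\\
\psi_x(t)&=\inf_{u\ge1}\ \max\Big(1,\frac{f_x(u)}{\sqrt u}\Big)\max\Big(\frac tu,\frac ut\Big)^{1/4}.
\end{align*}
We denote by $\BM$ a standard Brownian motion on the line.

\begin{Thm}\label{thm:degeneracy}
Let $\gamma>0$ and $\sigma\in\mathcal M^+(T)$. For each $x\in T$ the following conditions are equivalent.

(i) Almost surely, $\sum_{n\ge0}2^{\gamma^2n/2}\,\sigma(B(x,2^{-n}))\,e^{\gamma\BM(n\log2)}<\infty$.

(ii) Almost surely, $\BM(t)\le f_x(t)$ for all large $t$.

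(iii) $\displaystyle\int_1^\infty\psi_x(t)\,e^{-\psi_x(t)^2/2}\,\frac{dt}t<\infty$, the integrand being $0$ if $\psi_x=\infty$.

Moreover, if $R$ is the set of points where they hold, then the family $M_\e(R)$ is uniformly integrable, and $M_\e(T\setminus R)\to0$ in probability as $\e\to0$.
\end{Thm}

\begin{Rem}
In particular, $M_\e(T)$ is uniformly integrable if and only if (iii) holds $\sigma$-a.e. Dimension does not determine $R$. Suppose that for large $t$
\[
\sigma(B(x,e^{-t}))\approx\exp\big(-\tfrac12\gamma^2t-c\gamma\sqrt{2t\log\log t}\,\big),\qquad c>0 .
\]
Then the local dimension at $x$ is $\gamma^2/2$ for every $c$, while $x\in R$ exactly when $c>1$. A counterpart of (ii) for the differently normalized critical chaos, with envelopes of a Bessel process, appears in the work of Lacoin \cite{La}.
\end{Rem}

We next consider general cascades. Now $T$ may be any measurable space. Let $\Q_0=\{T\},\Q_1,\Q_2,\dots$ be finite measurable partitions of $T$, each refining the previous one. Cells of different generations are regarded as distinct, and $Q_n(x)$ is the cell of $\Q_n$ that contains $x$. To the cells of generations $n\ge1$ we attach independent weights $W_Q\ge0$ with $\E W_Q=1$. Their laws are arbitrary and may depend on $Q$. Put
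\[
Y_n(x)=\prod_{k=1}^nW_{Q_k(x)},\qquad Z_n=Z_n(\sigma)=\int_TY_n\,d\sigma .
\]
Let $\PP_x$ be the law obtained by replacing the distribution of each $W_{Q_n(x)}$ with the size-biased distribution $w\,\PP(W_{Q_n(x)}\in dw)$. With $v_Q=\E\min\{(W_Q-1)^2,1\}$, we define the random potential
\begin{equation}\label{potential}
\K_N\sigma(x)=\sigma(T)+\sum_{n=1}^N\sigma(Q_n)\,Y_{n-1}(x)\big(v_{Q_n}+W_{Q_n}\chi_{\{W_{Q_n}>2\}}\big),
\end{equation}
where $Q_n=Q_n(x)$, and we set $\K\sigma=\lim_N\K_N\sigma$. Only the weights on the branch through $x$ enter \eqref{potential}.

\begin{Thm}\label{thm:cascade}
Let $\sigma$ be a finite measure on $T$.

(i) For $1<r<\infty$ and every $N$,
\begin{equation}\label{main-cascade}
\E Z_N^r\approx\int_T\E_x\big[\K_N\sigma(x)^{r-1}\big]\,d\sigma(x),
\end{equation}
with constants that depend only on $r$.

(ii) Let $R=\{x:\PP_x(\K\sigma(x)<\infty)=1\}$. Then $Z_N(\sigma|_R)$ converges in $L^1$, and $Z_N(\sigma|_{T\setminus R})\to0$ almost surely.
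\end{Thm}

For identically distributed weights, the right-hand side of \eqref{main-cascade} reduces to a discrete Wolff energy.

\begin{Thm}\label{thm:iid}
Suppose that every $W_Q$ has the law of a nonconstant variable $W$. Then $x\in R$ if and only if $\sum_n\sigma(Q_n(x))Y_n(x)<\infty$ $\PP_x$-a.s. Moreover, let $1<r<\infty$ and $\E W^r<\infty$.

(i) If the law of $W$ on $(0,\infty)$ is not concentrated at one point, then
\[
\E Z_N^r\approx\sum_{n=0}^N(\E W^r)^n\sum_{Q\in\Q_n}\sigma(Q)^r .
\]

(ii) If $W$ takes only the values $0$ and $1/p$, then
\[
\E Z_N^r\approx\int_T\Big(\sum_{n=0}^Np^{-n}\sigma(Q_n(x))\Big)^{r-1}d\sigma(x).
\]
The constants depend only on $r$ and the law of $W$.
\end{Thm}

\begin{Rem}
For $r\le2$, the upper bounds in \eqref{main} and in Theorem \ref{thm:iid} follow from standard arguments, and we claim no novelty for them. We do not treat moments of order $r<1$, or Gaussian fields that do not satisfy \eqref{cov}.
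\end{Rem}

Our method comes from Verbitsky's proof \cite{V} of Wolff's inequality for the intrinsic potentials of \cite{CV}. There the $L^\theta$ norm of a sum $\sum\lambda_Q\chi_Q$ is expressed through $L^q$ averages of its local parts, with any $q<\theta$, and these averages are then estimated by a localized version of the problem (see also \cite{COV}, \cite{HV}). We apply this scheme to \eqref{potential} with $\theta=r-1$. The local problem is the cascade inside one cell. The strict inequality $q<\theta$ produces the geometric decay that turns the potential into a Wolff energy. Theorem \ref{thm:cascade}(ii) is the endpoint $r=1$ of the same estimates. We also use Peyri\`ere's change of measure \cite{KP}, and stopping arguments of the kind found in \cite{Bu} and \cite{KLS}.

In Sec.~\ref{sect:potentials} we relate $\K\sigma$ to the increments of the cascade. Sec.~\ref{sect:norms} contains the form of Verbitsky's inequality that we need. Theorems \ref{thm:cascade} and \ref{thm:iid} are proved in Sec.~\ref{sect:cascade}, and Theorems \ref{thm:moments} and \ref{thm:degeneracy} in Sec.~\ref{sect:gauss}.

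\section{Random potentials}\label{sect:potentials}

By homogeneity we may assume that $\sigma(T)=1$. Cells of measure zero are ignored. The Peyri\`ere measure is the probability $\PP^*(dx,d\omega)=\sigma(dx)\PP_x(d\omega)$. Under it, we write $\K_N=\K_N\sigma(x)$, $\K=\K\sigma(x)$ and $Q_n=Q_n(x)$. If $H\ge0$ depends on $x$ and on the weights of generations at most $N$, then
\begin{equation}\label{peyriere}
\E^*H=\E\int_TH\,Y_N\,d\sigma .
\end{equation}

We list the cells of generations $n\ge1$ in a sequence, one generation after another, and reveal their weights one at a time. Let $\mathcal F_Q^-$ and $\mathcal F_Q$ be the $\sigma$-algebras just before and just after $W_Q$ is revealed. For $Q\in\Q_n$ and $N\ge n$, put
\[
S_Q^-=\E[Z_N|\mathcal F_Q^-],\qquad S_Q=\E[Z_N|\mathcal F_Q],\qquad L_Q=\sigma(Q)\,Y_{n-1}|_Q .
\]
These do not depend on $N$, and
\begin{equation}\label{increment}
S_Q-S_Q^-=L_Q(W_Q-1),\qquad L_Q\le S_Q^-,\qquad L_QW_Q\le S_Q .
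\end{equation}
For an $\mathcal F_Q$-measurable $H\ge0$, formula \eqref{peyriere} gives
\begin{equation}\label{change}
\E^*[H\chi_Q(x)]=\E[HL_QW_Q].
\end{equation}
If $H$ is $\mathcal F_Q^-$-measurable, the right-hand side equals $\E[HL_Q]$.

In this notation, $\K_N=1+\sum_{n=1}^N(\lambda_n'+\lambda_n'')$, where
\[
\lambda_n'=L_{Q_n}v_{Q_n},\qquad \lambda_n''=L_{Q_n}W_{Q_n}\chi_{\{W_{Q_n}>2\}} .
\]
Let $S_N^*$ be the maximum of $1$ and of all $S_Q$ with $Q$ of generation at most $N$, and let $S^*=\sup_NS_N^*$. By \eqref{peyriere} and Doob's inequality,
\begin{equation}\label{doob}
\E^*(S_N^*)^{r-1}=\E\big[Z_N(S_N^*)^{r-1}\big]\le C\,\E Z_N^r,\qquad r>1 .
\end{equation}

\begin{Lem}\label{lem:energy}
(i) For $1<r<\infty$, with constants that depend only on $r$,
\[
\E Z_N^r\approx1+\E^*\sum_{n=1}^N\Big[\lambda_n'\,(S_{Q_n}^-)^{r-2}+\lambda_n''\,S_{Q_n}^{r-2}\Big].
\]

(ii) $\K<\infty$ holds $\PP^*$-a.s. on the set $\{S^*<\infty\}$.
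\end{Lem}

\begin{proof}
For a convex function $\Phi$, let
\[
D(a,\delta)=\Phi(a+\delta)-\Phi(a)-\Phi'(a)\delta\ge0 .
\]
Since $(S_Q)$ is a martingale,
\begin{equation}\label{bregman}
\E\Phi(Z_N)=\Phi(1)+\sum_Q\E\, D\big(S_Q^-,L_Q(W_Q-1)\big),
\end{equation}
where the sum is over the generations $1,\dots,N$. Terms with $L_Q=0$ vanish. Fix $Q$, and write $a=S_Q^-$, $L=L_Q$, $W=W_Q$ and $\delta=L(W-1)$, with $0<L\le a$.

To prove (i), take $\Phi(a)=a^r$, so that $D(a,\delta)\approx\delta^2(a+|\delta|)^{r-2}$. If $W\le2$, this is comparable to $L^2(W-1)^2a^{r-2}$. If $W>2$, it is comparable to $L^2W^2S_Q^{r-2}$. In the second case it is also at least $cL^2a^{r-2}$, because $\delta^2(a+\delta)^{r-2}$ increases with $\delta>0$, and $\delta>L$. Hence
\[
D(a,\delta)\approx L^2\min\{(W-1)^2,1\}\,a^{r-2}+L^2W^2\chi_{\{W>2\}}\,S_Q^{r-2}.
\]
We take expectations, use the independence of $W$ and $\mathcal F_Q^-$ in the first term, and apply \eqref{change}. This gives (i).

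To prove (ii), take $\Phi(a)=(1+a)^{-1}$. Then
\begin{align*}
D(a,\delta)&=\frac{\delta^2}{(1+a)^2(1+a+\delta)}\\
&\ge c\,\frac{L^2\min\{(W-1)^2,1\}}{(1+a)^3}+c\,\frac{L^2W^2\chi_{\{W>2\}}}{(1+S_Q)^3},
\end{align*}
by the same distinction of cases. The sum in \eqref{bregman} is now at most $1$. By \eqref{change}, $\E^*[\K_N(1+S^*)^{-3}]\le C$ for all $N$, and (ii) follows.
\end{proof}

We will also localize. For $Q\in\Q_n$, the weights of the descendants of $Q$ form a cascade on $Q$. Let $Z_N^Q$ and $\K_N^Q$ be its total mass and its potential for the measure $\sigma|_Q$, both stopped at the original generation $N$. For $x\in Q$,
\begin{equation}\label{local}
\K_N-\K_n\le Y_n\K_N^Q,\qquad Y_nZ_N^Q\le Z_N .
\end{equation}

\section{Equivalent norms for sums of adapted sequences}\label{sect:norms}

Let $\lambda_0,\dots,\lambda_N\ge0$ be adapted to a filtration $(\mathcal G_n)$ on a probability space. For $0<q<\theta<\infty$, put
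\[
\rho_n=\sum_{k=n}^N\lambda_k,\qquad \kappa_n=\big(\E[\rho_n^q|\mathcal G_n]\big)^{1/q},\qquad \kappa^*=\max_n\kappa_n .
\]
For dyadic filtrations, the next theorem is due to Verbitsky \cite[Theorem 3.2, Lemma 3.4]{V}. Our filtrations are not dyadic, so we include a proof. It follows \cite{V}, except for one estimate, where we use a good-$\lambda$ argument.

\begin{Thm}\label{thm:norms}
Suppose that $\E\rho_0^\theta<\infty$. Then
\begin{equation}\label{norms}
\E\rho_0^\theta\approx\E\sum_{n:\,\lambda_n>0}\lambda_n\kappa_n^{\theta-1}.
\end{equation}
If $\theta\ge1$, then also $\E\rho_0^\theta\approx\E(\kappa^*)^\theta$. The constants depend only on $q$ and $\theta$.
\end{Thm}

\begin{proof}
Write $A=\rho_0$, and let $B$ be the sum in \eqref{norms}. Doob's inequality in $L^{\theta/q}$ gives $\E(\kappa^*)^\theta\le C\,\E A^\theta$.

Let $\theta<1$. By Jensen's inequality, $\kappa_n^{\theta-1}\le\E[\rho_n^{\theta-1}|\mathcal G_n]$ on $\{\lambda_n>0\}$. Also $\theta\lambda_n\rho_n^{\theta-1}\le\rho_n^\theta-\rho_{n+1}^\theta$. Hence $\theta\,\E B\le\E A^\theta$. Conversely, $B\ge A(\kappa^*)^{\theta-1}$, and H\"older's inequality yields
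\[
\E A^\theta\le(\E B)^\theta\big(\E(\kappa^*)^\theta\big)^{1-\theta}\le C(\E B)^\theta(\E A^\theta)^{1-\theta}.
\]

Now let $\theta\ge1$. Then $B\le A(\kappa^*)^{\theta-1}$, so that
\[
\E B\le(\E A^\theta)^{1/\theta}\big(\E(\kappa^*)^\theta\big)^{1-1/\theta}.
\]
Both assertions therefore follow once we show that $\E A^\theta\le C\,\E B$.

Fix $t>0$ and $0<\eta<1$. Let $\tau$ be the first $n$ for which $\lambda_0+\dots+\lambda_n>t$ and $\kappa_n\le\eta t$. Suppose that $A>3t$ and $B\le(\eta t)^\theta$. The terms $\lambda_n$ with $\kappa_n>\eta t$ add up to at most $t$, and so do those with $\lambda_0+\dots+\lambda_n\le t$. Hence $\tau<\infty$ and $\rho_\tau>t$. By Chebyshev's inequality,
\[
\PP(\tau=n,\ \rho_n>t)\le\eta^q\,\PP(\tau=n).
\]
Since $\tau<\infty$ implies $A>t$, we obtain
\[
\PP(A>3t)\le\eta^q\,\PP(A>t)+\PP\big(B>(\eta t)^\theta\big).
\]
It remains to integrate against $t^{\theta-1}dt$ and to choose $\eta$ so that $\eta^q=3^{-\theta}/2$.
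\end{proof}

\begin{Cor}\label{cor:walk}
Let $\theta>0$, and let $\xi_1,\xi_2,\dots$ be independent copies of a positive nonconstant variable $\xi$ with $m=\E\xi^\theta<\infty$. Then, for all numbers $c_n\ge0$,
\[
\E\Big(\sum_{n=0}^Nc_n\,\xi_1\cdots\xi_n\Big)^\theta\approx\sum_{n=0}^Nc_n^\theta\,m^n,
\]
with constants that depend only on $\theta$ and the law of $\xi$.
\end{Cor}

\begin{proof}
We apply Theorem \ref{thm:norms} to $\lambda_n=c_n\xi_1\cdots\xi_n$, with $q=\min(1,\theta/2)$. By independence, $\kappa_n=k_n\xi_1\cdots\xi_n$ for some numbers $k_n$. Since $q\le1$,
\[
k_n^q\le\sum_{j\ge n}c_j^q\,(\E\xi^q)^{j-n}.
\]
Put $a_n=c_nm^{n/\theta}$ and $b_n=k_nm^{n/\theta}$. Then
\[
a_n^q\le b_n^q\le\sum_{j\ge n}a_j^q\,\delta^{j-n},\qquad \delta=m^{-q/\theta}\,\E\xi^q .
\]
Here $\delta<1$, because $q<\theta$ and $\xi$ is not constant. Young's convolution inequality in $\ell^{\theta/q}$ gives $\sum b_n^\theta\le C\sum a_n^\theta$.

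The right-hand side of \eqref{norms} equals $\sum a_nb_n^{\theta-1}$. If $\theta\ge1$, this sum lies between $\sum a_n^\theta$ and $\sum b_n^\theta$. If $\theta<1$, it is at most $\sum a_n^\theta$, while
\[
\sum a_n^\theta\le\Big(\sum a_nb_n^{\theta-1}\Big)^\theta\Big(\sum b_n^\theta\Big)^{1-\theta}.
\]
In both cases it is comparable to $\sum a_n^\theta$.
\end{proof}

\section{Proofs of Theorems \ref{thm:cascade} and \ref{thm:iid}}\label{sect:cascade}

We keep the normalization $\sigma(T)=1$, and first prove a distribution estimate for a truncated cascade.

\begin{Lem}\label{lem:trunc}
For $t\ge1$, let $\widetilde Z_N=\int_TY_N\chi_{\{\K_N\le t\}}\,d\sigma$. Then
\[
\E\widetilde Z_N^2\le\E^*\min(\K_N,t),\qquad \E(Z_N-\widetilde Z_N)=\PP^*(\K_N>t).
\]
Consequently, for all $t>0$,
\begin{equation}\label{tail}
\PP(Z_N>2t)\le2t^{-2}\,\E^*\min(\K_N,t).
\end{equation}
\end{Lem}

\begin{proof}
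The identity is a case of \eqref{peyriere}. For $Q\in\Q_n$, the function $\K_n$ is constant on $Q$, and we put
\[
\widetilde W_Q=W_Q\chi_{\{\K_n\le t\}},\qquad w_Q=\E[\widetilde W_Q|\mathcal F_Q^-]\le1 .
\]
Since $\K_n$ increases with $n$, the variable $\widetilde Z_N$ is the mass of the cascade with weights $\widetilde W_Q$. Telescoping, we get
\[
0\le\widetilde Z_N=1+\sum_QL_Q\chi_{\{\K_{n-1}\le t\}}(\widetilde W_Q-1)\le1+\sum_QL_Q(\widetilde W_Q-w_Q).
\]
The terms of the last sum are martingale differences.

If $\K_{n-1}+\lambda_n'>t$ on $Q$, then $\widetilde W_Q=w_Q=0$. Otherwise $\widetilde W_Q=W_Q$ whenever $W_Q\le2$, and therefore
\[
(\widetilde W_Q-1)^2\le\min\{(W_Q-1)^2,1\}+W_Q^2\chi_{\{W_Q>2,\ \K_n\le t\}} .
\]
The conditional variance of $\widetilde W_Q$ is at most the conditional mean of the left-hand side. By orthogonality and \eqref{change},
\[
\E\widetilde Z_N^2\le1+\E^*\sum_{n=1}^N\Big[\lambda_n'\chi_{\{\K_{n-1}+\lambda_n'\le t\}}+\lambda_n''\chi_{\{\K_n\le t\}}\Big].
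\]
The terms retained here form an initial segment of the series $1+\lambda_1'+\lambda_1''+\cdots$, with sum at most $t$. This proves the first assertion.

For $t\ge1$, estimate \eqref{tail} follows by applying Chebyshev's inequality to $\widetilde Z_N$ and to $Z_N-\widetilde Z_N$. For $t<1$ it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cascade}]
(i) Let $\theta=r-1$. We must show that $\E Z_N^r\approx\E^*\K_N^\theta$. Each side is finite exactly when $\E W_Q^r<\infty$ for all cells of positive measure in the generations $1,\dots,N$. So we may assume that both are finite.

Suppose first that $r\le2$. Lemma \ref{lem:energy}(i) gives
\[
\E^*[\K_N(S_N^*)^{\theta-1}]\le C\,\E Z_N^r .
\]
As in the proof of Theorem \ref{thm:norms}, we combine H\"older's inequality with the maximal inequality \eqref{doob}:
\begin{equation}\label{lower-small}
\E^*\K_N^\theta\le\Big(\E^*\big[\K_N(S_N^*)^{\theta-1}\big]\Big)^\theta\Big(\E^*(S_N^*)^\theta\Big)^{1-\theta}\le C\,\E Z_N^r .
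\end{equation}
For $r<2$, the reverse estimate follows by integrating \eqref{tail} against $t^{r-1}dt$, since
\[
\int_0^\infty t^{r-3}\min(K,t)\,dt=\Big(\frac1{r-1}+\frac1{2-r}\Big)K^{r-1}.
\]

Suppose next that $r\ge2$. By Lemma \ref{lem:energy}(i), H\"older's inequality and \eqref{doob},
\[
\E Z_N^r\le C\,\E^*\big[\K_N(S_N^*)^{\theta-1}\big]\le C\big(\E^*\K_N^\theta\big)^{1/\theta}\big(\E Z_N^r\big)^{1-1/\theta}.
\]
Hence $\E Z_N^r\le C\,\E^*\K_N^\theta$.

It remains to prove the reverse estimate for $r>2$. We apply Theorem \ref{thm:norms} under $\PP^*$, with $q=1<\theta$, $\lambda_0=1$ and $\lambda_n=\lambda_n'+\lambda_n''$. The $\sigma$-algebra $\mathcal G_n$ is generated by $Q_n(x)$ and the weights of generations at most $n$.

Given $\mathcal G_n$, with $Q_n(x)=Q$, the point $x$ and the weights below $Q$ are distributed according to the Peyri\`ere measure of the cascade localized to $Q$. Estimate \eqref{lower-small} with $r=2$, applied to this cascade, says that
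\[
\E^*[\K_N^Q|\mathcal G_n]\le C\,\E^*[Z_N^Q|\mathcal G_n].
\]
Together with \eqref{local}, this gives $\E^*[\rho_{n+1}|\mathcal G_n]\le C\,\E^*[Z_N|\mathcal G_n]$. Also $\lambda_n\le2S_N^*$ by \eqref{increment}. Therefore $\kappa_n\le C\,\E^*[S_N^*|\mathcal G_n]$. By Theorem \ref{thm:norms}, Doob's inequality under $\PP^*$, and \eqref{doob},
\[
\E^*\K_N^\theta\le C\,\E^*(\kappa^*)^\theta\le C\,\E^*(S_N^*)^\theta\le C\,\E Z_N^r .
\]

(ii) Let $Z_\infty=\lim Z_N$. Under $\PP_x$, the weights on the branch through $x$ are independent, positive and finite. So $\{\K\sigma(x)<\infty\}$ is a tail event, and $\PP^*(\K<\infty)=\sigma(R)$ by the zero-one law. We claim that
\begin{equation}\label{mass}
\E Z_\infty=\sigma(R).
\end{equation}

By Lemma \ref{lem:trunc}, the sequence $\widetilde Z_N\le Z_N$ is bounded in $L^2$. It is a nonnegative supermartingale, so it converges in $L^1$. Thus
\[
\E Z_\infty\ge\lim_N\E\widetilde Z_N=\PP^*(\K\le t).
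\]
On the other hand, Fatou's lemma, \eqref{peyriere} and Lemma \ref{lem:energy}(ii) give
\[
\E[Z_\infty;\,S^*\le t]\le\lim_N\PP^*(S_N^*\le t)=\PP^*(S^*\le t)\le\PP^*(\K<\infty).
\]
Since $S^*<\infty$ $\PP$-a.s., we obtain \eqref{mass} by letting $t\to\infty$ in both estimates.

The potential of $\sigma|_R$ is at most that of $\sigma$. Hence \eqref{mass}, applied to $\sigma|_R$, gives $\E Z_\infty(\sigma|_R)=\sigma(R)$, and $Z_N(\sigma|_R)$ converges in $L^1$ by Scheff\'e's lemma. Subtracting from \eqref{mass}, we get $\E Z_\infty(\sigma|_{T\setminus R})=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iid}]
Now $v_Q=v\in(0,1]$ for all $Q$, and
\[
\tfrac v3(1+w)\le v+w\chi_{\{w>2\}}\le1+w,\qquad w\ge0 .
\]
Since $\sigma(Q_n)\le\sigma(Q_{n-1})$, it follows that
\[
\K_N\sigma(x)\approx\sum_{n=0}^N\sigma(Q_n(x))\,Y_n(x).
\]
This gives the description of $R$.

Under $\PP_x$, the variable $Y_n(x)$ is a product of $n$ independent copies of the size-biased weight $\xi$, and $\E\xi^{r-1}=\E W^r$. In case (i), $\xi$ is not constant. We apply Corollary \ref{cor:walk} with $c_n=\sigma(Q_n(x))$ and $\theta=r-1$, integrate in $x$, and use \eqref{main-cascade}. In case (ii), $\xi=1/p$, and the assertion is \eqref{main-cascade} itself.
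\end{proof}

\section{Proofs of Theorems \ref{thm:moments} and \ref{thm:degeneracy}}\label{sect:gauss}

Let $h=\gamma^2/2$. Given $\e$, choose $N$ with $2^{-N-1}<\e\le2^{-N}$, and write $M=M_\e$, $\Gamma=\Gamma_\e$. No constant below depends on $\e$ or $\sigma$. We use two standard facts (see \cite{K1}, \cite{RV}).

The first is the Cameron--Martin formula: for measurable $H\ge0$,
\begin{equation}\label{shift}
\E\int H(x,M)\,M(dx)=\int\E\, H\big(x,e^{\gamma^2\Gamma(x,\cdot)}M\big)\,d\sigma(x).
\end{equation}

The second is Kahane's convexity inequality. For a centered Gaussian field $X$ and a finite measure $\nu$, put $m(X,\nu)=\int e^{\gamma X-h\E X^2}d\nu$. Let $X'$ be a centered Gaussian field that is constant on the cells of a finite Borel partition, and whose covariance is at most $\Gamma+C$ on a set carrying $\nu$. Then, for convex $\Phi$ of polynomial growth,
\[
\E\Phi(m(X',\nu))\le\E\Phi(\Xi\,m(X_\e,\nu)),
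\]
where $\Xi$ is an independent lognormal variable of mean one whose law depends only on $\gamma$ and $C$. It follows that
\begin{align}
\E\, m(X',\nu)^r&\le C\,\E\, m(X_\e,\nu)^r,\qquad r\ge1,\label{convex}\\
\E\Phi(m(X_\e,\nu))&\le C\,\E\Phi(m(X',\nu)),\label{concave}
\end{align}
the latter for concave nondecreasing $\Phi$ with $\Phi(0)=0$. To get \eqref{concave}, note that $\Phi(\Xi a)\ge\min(1,\Xi)\Phi(a)$.

Let $\D_n$ be the cubes of side $2^{-n}$ of a dyadic lattice, intersected with $T$. Attach independent $\mathcal N(0,\log2)$ variables to the cubes of generations $1,\dots,N$, and let $X'(x)$ be their sum over the cubes containing $x$. By \eqref{cov}, the covariance of $X'$ is at most $\Gamma+C$. Moreover, $m(X',\nu)=Z_N(\nu)$ for a cascade with identically distributed lognormal weights, which we call the \textit{lognormal cascade} of the lattice. For it, $\E W^r=2^{hr(r-1)}$, and under $\PP_x$ the sequence $Y_n(x)$ has the law of
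\[
\Pi_n=2^{hn}e^{\gamma\BM(n\log2)}.
\]

Finally, for $x\in T$, let $B_0=T$ and $B_n=T\cap B(x,2^{-n})$ for $n\ge1$. Let $A_n=B_n\setminus B_{n+1}$ for $n<N$, and $A_N=B_N$. By \eqref{cov}, for $0\le n\le N$,
\begin{gather}
\Gamma(x,y)\le n\log2+C\qquad(y\in A_n),\label{g1}\\
\Gamma(y,z)\ge n\log2-C\qquad(y,z\in B_n),\label{g2}\\
\min\{\Gamma(x,z),\Gamma(y,z)\}\le n\log2+C\qquad(y\in A_n,\ z\in T).\label{g3}
\end{gather}

\begin{proof}[Proof of Theorem \ref{thm:moments}]
Let $\theta=r-1$. Using the standard dyadic lattice, put
\[
s_n=\sum_{Q\in\D_n}\sigma(Q)^r,\qquad e_n=2^{hr\theta n}s_n .
\]
For $\rho\approx2^{-n}$ we have $\int\sigma(B(x,\rho))^\theta d\sigma(x)\approx s_n$. Hence $\mathcal E^\e_{\beta,r}[\sigma]\approx\sum_{n\le N}e_n$, and \eqref{main} is equivalent to
\begin{equation}\label{goal}
\E\, M(T)^r\approx\sum_{n=0}^Ne_n .
\end{equation}
The lower bound in \eqref{goal} follows from \eqref{convex} and Theorem \ref{thm:iid}(i), applied to the lognormal cascade.

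We prove the upper bound by induction on $\lceil r\rceil$. Let $r\le2$. By \eqref{g2}, we may apply \eqref{concave} to $\sigma|_{A_n}$, with a constant field $X'$ of variance $n\log2$. This gives
\[
\E\, M(A_n)^\theta\le C\,2^{h\theta(\theta-1)n}\sigma(B_n)^\theta .
\]
By \eqref{shift}, \eqref{g1} and the subadditivity of $a\mapsto a^\theta$,
\[
\E\, M(T)^r\le C\int\sum_{n=0}^N2^{2h\theta n}\,\E\, M(A_n)^\theta\,d\sigma(x)\le C\sum_{n=0}^Ne_n .
\]

Now let $r>2$. We first bound the moment by localized moments of lower order. For each $x$, summation by parts gives
\[
M(T)^\theta\le\theta\sum_{n=0}^NM(A_n)\,M(B_n)^{\theta-1}.
\]
We integrate this against $M(dx)$, and apply \eqref{shift} at $x$ and again at $y\in A_n$. Thus $\E\, M(T)^r\le\theta\sum_nJ_n$, where
\[
J_n=\int\!\!\int_{A_n}e^{\gamma^2\Gamma(x,y)}\,\E\Big(\int_{B_n}e^{\gamma^2\Gamma(x,z)+\gamma^2\Gamma(y,z)}M(dz)\Big)^{r-2}d\sigma(y)\,d\sigma(x).
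\]
By \eqref{g3}, the inner exponential is at most
\[
C\,2^{2hn}\big(e^{\gamma^2\Gamma(x,z)}+e^{\gamma^2\Gamma(y,z)}\big).
\]
For $Q\in\D_n$, let $Q^*$ be the union of $Q$ and its neighbors in $\D_n$. If $x\in Q$, then $B_n\subset Q^*$. Using \eqref{g1} and the symmetry in $x$ and $y$, and then \eqref{shift} in reverse, we obtain
\begin{align*}
J_n&\le C\,2^{2h\theta n}\sum_{Q\in\D_n}\sigma(Q^*)\int_{Q^*}\E\Big(\int_{Q^*}e^{\gamma^2\Gamma(x,z)}M(dz)\Big)^{r-2}d\sigma(x)\\
&=C\,2^{2h\theta n}\sum_{Q\in\D_n}\sigma(Q^*)\,\E\, M(Q^*)^\theta .
\end{align*}

The induction hypothesis, applied to $\sigma|_{Q^*}$ with the exponent $\theta>1$, gives
\[
\E\, M(Q^*)^\theta\le C\sum_{k=n}^N2^{h\theta(\theta-1)k}\sum_{P\in\D_k,\,P\subset Q^*}\sigma(P)^\theta .
\]
Here the generations $k<n$ have been dropped, since their total contribution is at most a constant times that of $k=n$. By H\"older's inequality,
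\[
\sum_{P\in\D_k,\,P\subset Q^*}\sigma(P)^\theta\le\sigma(Q^*)^{1/\theta}\Big(\sum_{P\in\D_k,\,P\subset Q^*}\sigma(P)^r\Big)^{1-1/\theta}.
\]
We apply H\"older's inequality once more, in the sum over $Q$, and use the bounded overlap of the sets $Q^*$. This yields
\begin{align*}
J_n&\le C\sum_{k=n}^N2^{2h\theta n+h\theta(\theta-1)k}\,s_n^{1/\theta}s_k^{1-1/\theta}\\
&=C\sum_{k=n}^N2^{-h(\theta-1)(k-n)}\,e_n^{1/\theta}e_k^{1-1/\theta}.
\end{align*}
Since $e_n^{1/\theta}e_k^{1-1/\theta}\le e_n+e_k$, summation over $n$ completes the proof of \eqref{goal}.

The equivalence of (i) and (ii) follows from \eqref{main}. If $\beta<d$, then (ii) and (iii) are equivalent by \eqref{wolff}. If $\beta\ge d$, both fail, because $s_n\ge2^{-d\theta n}\sigma(T)^r$.
\end{proof}

For Theorem \ref{thm:degeneracy} we need a form of the Kolmogorov--Petrovskii--Erd\H{o}s test that requires no monotonicity. We prove it by the classical second moment argument (see \cite{E}). Let $O(s)=e^{-s/2}\BM(e^s)$. This is a stationary Gaussian process with covariance $e^{-|s-s'|/2}$.

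\begin{Lem}\label{lem:test}
Let $\phi:[0,\infty)\to[1,\infty]$, and put $\psi(s)=\inf_{u\ge0}\phi(u)e^{|s-u|/4}$. Then $O(s)\le\phi(s)$ for all large $s$, almost surely, if and only if
\[
\int_0^\infty\psi\, e^{-\psi^2/2}\,ds<\infty .
\]
\end{Lem}

\begin{proof}
We may assume that $\psi$ is finite. Then $1\le\psi\le\phi$, and $\log\psi$ is Lipschitz with constant $1/4$. Partition $[0,\infty)$ into intervals $I_j=[t_j,t_{j+1})$ of length $\psi_j^{-2}$, where $\psi_j=\psi(t_j)$. On $I_j$ we have $|\psi^2-\psi_j^2|\le1$. So the integral is comparable to $\sum p_j$, where $p_j=\psi_j^{-1}e^{-\psi_j^2/2}$.

By the reflection principle, the probability that $O$ exceeds $\psi$ somewhere on $I_j$ is at most $Cp_j$. The Borel--Cantelli lemma gives sufficiency.

Suppose now that the integral diverges. We show that, with positive probability, $O(s)>\phi(s)$ for arbitrarily large $s$. This is clear if $\liminf_{s\to\infty}\phi(s)<\infty$, so we assume that $\phi\to\infty$.

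Call $j$ a contact index if $\phi(u_j)^2\le\psi(u_j)^2+1$ for some $u_j\in I_j$. Given $s$, choose $u$ with
\[
\phi(u)^2e^{|s-u|/2}\le\psi(s)^2+1 .
\]
Since $\psi(s)^2\le\psi(u)^2e^{|s-u|/2}$, the point $u$ lies in an interval $I_j$ with a contact index $j$. Moreover,
\[
\psi(s)^2\ge\psi_j^2+\tfrac14\psi_j^2|s-t_j|-C .
\]
The set of all $s$ that satisfy this inequality for a given $j$ contributes at most $Cp_j$ to the integral. Hence $\sum p_j=\infty$ over the contact indices. We keep only large contact indices of one parity, chosen so that the sum still diverges. The events $E_j=\{O(u_j)>\phi(u_j)\}$ satisfy $\PP(E_j)\approx p_j$.

Let $i\ne j$, and suppose that $a=\phi(u_j)\ge b=\phi(u_i)$. Put $\Delta=|u_i-u_j|$ and $\varrho=e^{-\Delta/2}$. Since $j$ is a contact index,
\[
a^2\le b^2e^{\Delta/2}+1,\qquad\text{and so}\qquad \varrho a\le be^{-\Delta/4}+1/b .
\]
We have $O(u_i)=\varrho O(u_j)+\sqrt{1-\varrho^2}\,g$, where $g$ is a standard normal variable independent of $O(u_j)$. Given $E_j$, the overshoot $O(u_j)-a$ exceeds $y$ with probability at most $e^{-ay}$. Conditioning on the overshoot, we obtain
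\begin{align*}
\PP(E_i\cap E_j)&\le C\,\PP(E_j)\exp\big(-cb^2\min(\Delta,1)\big),\\
\PP(E_i\cap E_j)&\le C\,\PP(E_i)\PP(E_j)\qquad\text{if }\varrho ab\le1 .
\end{align*}

Fix $j$, and consider the indices $i$ with $b\le a$ and $\varrho ab>1$. For them, $\Delta\le4\log a$ and $a\le2b^3$. The points $u_i$ with $\phi(u_i)\le a$ are $ca^{-2}$-separated. If $\Delta\le1$, then $b\ge a/2$, so the exponential factors in the first estimate have a bounded sum over these $i$. There are at most $Ca^2\log a$ remaining indices, and for each of them the factor is at most $\exp(-ca^{2/3})$. Thus, with $\Sigma_n=\sum_{j\le n}\PP(E_j)\to\infty$,
\[
\sum_{i,j\le n}\PP(E_i\cap E_j)\le C\,\Sigma_n^2+C\,\Sigma_n .
\]
By the Kochen--Stone lemma \cite{KS}, infinitely many $E_j$ occur with positive probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degeneracy}]
The $n$-th term of the series in (i) equals
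\[
\exp\big(\gamma\BM(t_n)-\gamma f_x(t_n)\big),\qquad t_n=n\log2 .
\]
For each real $c$, the function $c\log(1+t)$ has a square integrable derivative. By the Cameron--Martin theorem, adding it to $f_x$ does not affect condition (ii). Taking $c=-2/\gamma$, we see that (ii) implies (i).

Conversely, assume (i). Then a.s. $\BM(t_n)\le f_x(t_n)$ for large $n$. On $[t_n,t_{n+1}]$ we have $f_x\ge f_x(t_n)-\gamma$, and a.s. $\BM\le\BM(t_n)+\log n$ for large $n$. So a.s. $\BM(t)\le f_x(t)+2\log(1+t)$ for large $t$, and (ii) follows.

Condition (ii) is not affected if $f_x(t)$ is replaced by $\max(f_x(t),\sqrt t)$, since either version of it forces $f_x(t)/\sqrt t\to\infty$. Hence (ii) and (iii) are equivalent by Lemma \ref{lem:test}, with $t=e^s$.

We next prove that $M_\e(R)$ is uniformly integrable. Let $\Phi_t(a)=\min(1,a/t)$. For fixed $x$, consider the field $X'$ that equals $\BM(n\log2)$ on $A_n$. By \eqref{g2}, its covariance is at most $\Gamma+C$. By \eqref{shift}, \eqref{g1} and \eqref{concave},
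\begin{align*}
\E\big[M(R)\,\Phi_t(M(R))\big]&\le C\int_R\E\,\Phi_t\Big(\sum_{n=0}^N2^{2hn}M(A_n)\Big)d\sigma(x)\\
&\le C\int_R\E\,\Phi_t\Big(\sum_{n=0}^\infty\sigma(B_n)\,\Pi_n\Big)d\sigma(x).
\end{align*}
The last integral does not depend on $\e$. By (i) and dominated convergence, it tends to $0$ as $t\to\infty$.

It remains to treat $T\setminus R$. We use the shifted lattices
\[
\D_n^z=\big\{2^{-n}\big([0,1)^d+k+(-1)^nz\big):k\in\mathbb Z^d\big\},\qquad z\in\{0,\tfrac13,\tfrac23\}^d .
\]
For each $n\ge4$, the ball $B(x,2^{-n})$ is contained in the cube $Q^z_{n-3}(x)$ for at least one $z$. Let $R_z$ be the set of points at which $\sum_n\sigma(Q_n^z(x))\Pi_n<\infty$ a.s. The sequence $(\Pi_{n+3}/\Pi_3)$ has the same law as $(\Pi_n)$, so $\bigcap_zR_z\subset R$.

By Theorems \ref{thm:cascade}(ii) and \ref{thm:iid}, the lognormal cascade of the lattice $\D^z$ satisfies $Z_N(\sigma|_{T\setminus R_z})\to0$ a.s. Therefore, by \eqref{concave},
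\[
\E\,\Phi_1\big(M_\e(T\setminus R_z)\big)\le C\,\E\,\Phi_1\big(Z_N(\sigma|_{T\setminus R_z})\big)\to0\qquad\text{as }\e\to0 .
\]
The finitely many sets $T\setminus R_z$ cover $T\setminus R$. Hence $M_\e(T\setminus R)\to0$ in probability.
\end{proof}

\end{document}
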